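\documentclass{amsart}
\usepackage{amssymb,hyperref}
\usepackage[margin=2.8cm]{geometry}
\swapnumbers
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{assumption}[theorem]{Assumption}
\numberwithin{equation}{section}
\newcommand{\bbE}{\mathbb E}
\newcommand{\bbP}{\mathbb P}
\newcommand{\bbR}{\mathbb R}
\newcommand{\cC}{\mathcal C}
\newcommand{\cF}{\mathcal F}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\cT}{\mathcal T}
\newcommand{\gam}{\gamma}
\newcommand{\te}{\theta}
\newcommand{\ve}{\varepsilon}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}
\title[The Casher--Lebowitz law]{The Casher--Lebowitz law, its exact constant and self-averaging for harmonic chains with singular or mixing random masses}
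\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the stationary heat current $J_n$ through a harmonic chain of $n$ random masses with fixed ends, placed between two Langevin baths. The Casher--Lebowitz conjecture states that $J_n$ is of order $n^{-3/2}$. It was known for the mean current, up to multiplicative constants, when the masses are iid with a smooth density. We prove that $n^{3/2}J_n$ converges in $L^1$ to an explicit constant for iid masses with any non-degenerate law compactly supported in $(0,\infty)$, including a mixture of two isotopes. The same holds for a class of $\phi$-mixing masses. The proof treats the Pr\"ufer phase as a skew product over the sequence of masses and uses an $L^\infty$ martingale-coboundary decomposition. Integration over the frequency takes the place of smoothness of the mass distribution.
\end{abstract}
\maketitle

\section{Introduction and a preview of the main results}
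\subsection{Heat conduction in disordered harmonic chains}
Consider $n$ particles joined by unit springs and attached to a wall at each end. The first and last particles are in contact with heat baths at temperatures $T_1$ and $T_2$. Let $J_n$ be the stationary energy current. Fourier's law would make $J_n$ of order $n^{-1}$, while for equal masses $J_n$ does not decay at all.

For random masses, a mode of small frequency $w$ is localized on a length of order $w^{-2}$, see \cite{MI}. Hence only frequencies $w=O(n^{-1/2})$ should cross the chain. The walls weaken the coupling of these modes to the baths by a factor $w^2$, which suggests that
\begin{equation}\label{conj}
J_n\asymp (T_1-T_2)\,n^{-3/2}.
\end{equation}
This prediction goes back to Casher and Lebowitz \cite{CL} and Visscher \cite{Vis}. For the related model of Rubin and Greer \cite{RG} the exponent is $1/2$ instead, see \cite{KPW,Ver}. We refer to \cite{Dhar} for a survey and to \cite{RD} for heuristics about the prefactor.

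\subsection{Earlier results and the remaining problem}
The closest earlier work is by Ajanki and Huveneers \cite{AH}. They proved that $n^{3/2}\bbE[J_n]/(T_1-T_2)$ stays between two positive constants when the masses are iid and have a density which is compactly supported in $(0,\infty)$ and continuously differentiable, with bounded derivative, inside its support.

Their assumption excludes the basic physical example, a random mixture of two isotopes. The obstacle is that the transmission coefficient at frequency $w$ is of order one only when a certain phase lies in a window of width $w^2$. An estimate at a fixed frequency therefore requires information about the law of the phase on that very small scale. To the best of our knowledge, \eqref{conj} has remained open for discrete mass distributions and for dependent masses. The existence of $\lim n^{3/2}\bbE[J_n]$ and the concentration of $J_n$ around its mean do not seem to be known for any mass distribution.

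\subsection{Our new results and the method of the proofs}
We settle these questions for iid masses with an arbitrary non-degenerate law compactly supported in $(0,\infty)$, and for a class of mixing masses. For example, if both baths have friction $\gam$ and the iid masses have mean $\bar m$ and variance $\sigma^2>0$, then
$$
n^{3/2}J_n\longrightarrow (T_1-T_2)\,\frac{32\,\gam\,\bar m^2}{\pi^{3/2}\sigma^3}\int_0^\infty\frac{yK_1(y)}{\cosh y}\,dy\qquad\text{in }L^1,
$$
where $K_1$ is the modified Bessel function of the second kind.

Our starting point is Hafouta's treatment \cite{Haf} of skew products with a mixing base and expanding fibers, from which we take two ideas. First, summable $\phi$-mixing coefficients give a martingale-coboundary decomposition, in the sense of Gordin \cite{Gor}, with \emph{bounded} terms, so that the Azuma--Hoeffding inequality applies. Second, a fiberwise quantity can be replaced by a function of a limited stretch of the base sequence, after which the mixing of the base decouples it from distant events. In our problem the fiber maps do not expand. They are circle maps close to small rotations.

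\subsubsection{\textbf{Frequencies of order $n^{-1/2}$ via martingale methods}}
The first idea gives concentration inequalities for the Pr\"ufer amplitude and a joint central limit theorem at two frequencies. The underlying expansion is that of Pastur and Figotin \cite{PF}. It was adapted to mixing potentials in \cite{CS,BS,SS}, and the scaling regime is the one studied in \cite{KVV}. We then write the transmission coefficient as a smooth factor times a Poisson kernel in the phase. Replacing this kernel by its mean is the random phase approximation of \cite{ATAF}. We justify it by an integration by parts in the frequency, which needs no fine information about the law of the phase.

\subsubsection{\textbf{Larger frequencies via decoupling}}
Just above $n^{-1/2}$, the usual exponential bound on the transmission misses the factor $w^2$. We recover it from deterministic sum rules. Following the second idea, we replace the spectral density at the left end by that of the left half of the chain, which is almost independent of the resonances at the right end. This is a variant of the elimination of double resonances in localization theory, see \cite{DK}.

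\section{Preliminaries and main results}
\subsection{The chain}
Let $n\ge2$, $\gam_1,\gam_2>0$ and $q_0=q_{n+1}=0$. The dynamics is given by $dq_j=p_jm_j^{-1}dt$ and
$$
dp_j=(q_{j+1}-2q_j+q_{j-1})dt+\delta_{j,1}\Big(\sqrt{2\gam_1T_1}\,dW_1-\frac{\gam_1p_1}{m_1}dt\Big)+\delta_{j,n}\Big(\sqrt{2\gam_2T_2}\,dW_2-\frac{\gam_2p_n}{m_n}dt\Big),
$$
where $W_1,W_2$ are independent Brownian motions. Let $\mathsf L$ be the $n\times n$ matrix with $2$ on the diagonal and $-1$ next to it. Set $\mathsf m=\operatorname{diag}(m_1,\dots,m_n)$, $\Gamma=\gam_1e_1e_1^T+\gam_2e_ne_n^T$ and
$$
G(z)=(\mathsf L-z^2\mathsf m-iz\Gamma)^{-1}.
$$
For given masses there is a unique stationary state, and its current is (see \cite{CL,Dhar})
\begin{equation}\label{J}
J_n=\frac{T_1-T_2}{2\pi}\int_0^\infty\cT_n(w)\,dw,\qquad \cT_n(w)=4\gam_1\gam_2w^2|G_{1n}(w)|^2 .
\end{equation}
This formula is all that we use about the dynamics.

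\subsection{The masses}
Let $(m_j)_{j\in\mathbb Z}$ be a stationary sequence with values in $[m_-,m_+]\subset(0,\infty)$. Let $\cF_j$ and $\cF^j$ be the $\sigma$-algebras generated by $(m_l)_{l\le j}$ and by $(m_l)_{l\ge j}$, respectively. Set
$$
\phi_r=\sup\{|\bbP(B|A)-\bbP(B)|:\ A\in\cF_0,\ \bbP(A)>0,\ B\in\cF^r\},
$$
and let $\phi_{r,R}$ be the same coefficient for the reversed sequence $(m_{-j})$. Write $\bar m=\bbE[m_0]$ and $y_j=m_j-\bar m$.

\begin{assumption}\label{A1}
We have $\sum_r(\phi_r+\phi_{r,R})<\infty$ and $\sigma^2:=\sum_{j\in\mathbb Z}\bbE[y_0y_j]>0$.
\end{assumption}

The second assumption excludes transparency at a positive frequency. Set
$$
A_j(w)=\begin{pmatrix}2-m_jw^2&-1\\1&0\end{pmatrix}.
$$

\begin{assumption}\label{A2}
For every $w>0$ there are $N\ge1$ and $\ve>0$ such that almost surely, for all unit vectors $v\in\bbR^2$,
$$
\bbE\big[\log|A_N(w)\cdots A_1(w)v|\,\big|\,\cF_0\big]\ge\ve.
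$$
\end{assumption}

\subsection{Main results}
Define
$$
\cC(\gam_1,\gam_2)=\frac{32\,\bar m^2\,\gam_1\gam_2}{\pi^{3/2}\sigma^3}\int_{-\infty}^\infty\frac{|y|K_1(|y|)}{\gam_1e^{-y}+\gam_2e^{y}}\,dy\in(0,\infty).
$$

\begin{theorem}\label{Main}
Under Assumptions \ref{A1} and \ref{A2}, for every compact set $\mathcal K\subset(0,\infty)^2$,
$$
\lim_{n\to\infty}\bbE\Big[\sup_{(\gam_1,\gam_2)\in\mathcal K}\big|n^{3/2}J_n-(T_1-T_2)\,\cC(\gam_1,\gam_2)\big|\Big]=0 .
$$
\end{theorem}

\begin{theorem}\label{Ex}
Assumptions \ref{A1} and \ref{A2} hold in each of the following cases.

(i) The masses are iid and not almost surely constant.

(ii) The masses form a stationary irreducible Markov chain on a finite set, and for some states $m\ne m'$ the transitions $m\to m$, $m\to m'$ and $m'\to m$ have positive probability.
\end{theorem}

In \cite{CL,AH} the frictions are proportional to the end masses. Since $\cC$ is continuous and $m_1,m_n$ are asymptotically independent, the uniformity in Theorem \ref{Main} yields the following.

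\begin{corollary}
Let Assumptions \ref{A1} and \ref{A2} hold, and let $\gam_1=\lambda m_1$ and $\gam_2=\lambda m_n$ for some $\lambda>0$. Then $n^{3/2}J_n-(T_1-T_2)\cC(\lambda m_1,\lambda m_n)\to0$ in $L^1$, and
$$
\lim_{n\to\infty}n^{3/2}\bbE[J_n]=(T_1-T_2)\,\bbE[\cC(\lambda m,\lambda m')],
$$
where $m,m'$ are independent copies of $m_0$.
\end{corollary}

Theorem \ref{Ex} is proved in Section \ref{SecEx}. Theorem \ref{Main} follows from two propositions, in which $\gam_1,\gam_2$ are fixed. For $x>0$ let $Z_x$ be a normal variable whose mean and variance both equal $t_x=\sigma^2x^2/(8\bar m)$, and set
$$
h(x)=4\gam_1\gam_2\sqrt{\bar m}\,x^2\,\bbE\Big[\frac1{\gam_1+\gam_2e^{2Z_x}}\Big].
$$

\begin{proposition}\label{Win}
Under Assumption \ref{A1}, for every compactly supported $C^1$ function $\psi$ on $(0,\infty)$,
$$
n^{3/2}\int\psi(\sqrt n\,w)\cT_n(w)\,dw\to\int\psi(x)h(x)\,dx\quad\text{in }L^1.
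$$
\end{proposition}

\begin{proposition}\label{Tail}
Under Assumptions \ref{A1} and \ref{A2},
$$
\lim_{K\to\infty}\limsup_{n\to\infty}\,n^{3/2}\,\bbE\int_{\{w>0:\ \sqrt n\,w\notin[1/K,K]\}}\cT_n(w)\,dw=0.
$$
\end{proposition}

These are proved in Sections \ref{SecWin} and \ref{SecTail}.

\begin{proof}[Proof of Theorem \ref{Main} based on Propositions \ref{Win} and \ref{Tail}]
Substitute $t=t_x$, so that $x^2dx=\frac12(8\bar m/\sigma^2)^{3/2}t^{1/2}dt$. The density of $Z_x$ is $(2\pi t)^{-1/2}e^{y}e^{-y^2/(2t)-t/2}$, and $\int_0^\infty e^{-y^2/(2t)-t/2}dt=2|y|K_1(|y|)$. Hence $\int_0^\infty h=2\pi\cC(\gam_1,\gam_2)$.

Take $\psi$ with values in $[0,1]$ and equal to $1$ on $[1/K,K]$. Letting $n\to\infty$ and then $K\to\infty$, we obtain the convergence in $L^1$ for fixed frictions. By \eqref{Tform} below, multiplying $\gam_1$ and $\gam_2$ by numbers in $[e^{-\ve},e^{\ve}]$ multiplies $\cT_n$ by a factor in $[e^{-2\ve},e^{2\ve}]$. The uniformity follows by using a finite net in $\mathcal K$.
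\end{proof}

From now on $C$ and $c$ denote positive constants which may change from line to line. They depend only on the law of the masses and on $\gam_1,\gam_2$, unless stated otherwise.

\section{Deterministic estimates}
\subsection{The transmission coefficient and sum rules}
Let $a$ and $b$ be the solutions of
\begin{equation}\label{Rec}
v_{j+1}+v_{j-1}=(2-m_jz^2)v_j
\end{equation}
with $(a_0,a_1)=(0,1)$ and $(b_0,b_1)=(1,0)$. Then $a_{j+1}b_j-a_jb_{j+1}=1$ for all $j$. Set $u=a+i\gam_1zb$.

Write $s=-iz$. The Hermitian part of $s^{-1}G(z)^{-1}=s^{-1}\mathsf L+s\,\mathsf m+\Gamma$ is positive definite when $\Im z>0$. For real $z\ne0$, a vector in the kernel of this matrix has vanishing first coordinate, and so it is zero by \eqref{Rec}. Since $\mathsf L$ is invertible, the symmetric rational matrix $G$ has no poles in the closed upper half plane.

The last column of $G$ solves the homogeneous equations at the sites $1,\dots,n-1$, and so it is a multiple of $u$. The equation at site $n$ gives
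\begin{equation}\label{Col}
G_{jn}=u_j/D,\qquad D=u_{n+1}-i\gam_2zu_n.
\end{equation}
Expanding $|D|^2$ at a real frequency $w>0$, we get
\begin{equation}\label{Tform}
\frac4{\cT_n(w)}=2+\frac{a_{n+1}^2}{\gam_1\gam_2w^2}+\frac{\gam_2}{\gam_1}a_n^2+\frac{\gam_1}{\gam_2}b_{n+1}^2+\gam_1\gam_2w^2b_n^2 .
\end{equation}

Next, set $U_j(z)=\Im\big(zG_{jj}(z)\big)=\Re\big(sG_{jj}(z)\big)$. This function is bounded and harmonic in the upper half plane. It is therefore the Poisson integral of its boundary values, which are even in $w$. With $v=G(z)e_j$, the formula for $s^{-1}G^{-1}$ gives
\begin{equation}\label{En}
U_j(z)=|s|^2\Big(\Re(s^{-1})\langle v,\mathsf Lv\rangle+\Re(s)\langle v,\mathsf mv\rangle+\gam_1|v_1|^2+\gam_2|v_n|^2\Big)\ge0.
\end{equation}

\begin{lemma}\label{Sum}
(i) For $w>0$ and $1\le j\le n$ we have $\cT_n(w)a_j(w)^2\le4\gam_1U_j(w)$. In particular $\cT_n\le4\gam_1U_1$.

(ii) For all $W>0$ and $1\le j\le n$ we have $\int_0^WU_j(w)\,dw\le CW$.

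(iii) We have $\int_0^\infty w^{-2}U_1(w)\,dw\le\pi/2$. If $n\ge4$ and $2/n\le W\le1$, then $\int_0^WU_1(w)\,dw\le CW^3$.
\end{lemma}
\begin{proof}
(i) By \eqref{Col} and \eqref{En}, $\cT_n|u_j|^2=4\gam_1\gam_2w^2|G_{jn}|^2\le4\gam_1U_j$. Moreover $a_j=\Re u_j$.

(ii) The Poisson formula at $z=iW$ reads
\begin{equation}\label{Poi}
G_{jj}(iW)=\frac2\pi\int_0^\infty\frac{U_j(w)}{W^2+w^2}\,dw .
\end{equation}
On the other hand,
\begin{equation}\label{Var}
G_{jj}(iW)=\max_{v\in\bbR^n\setminus\{0\}}\frac{v_j^2}{\langle v,(\mathsf L+W^2\mathsf m+W\Gamma)v\rangle}.
\end{equation}
This is at most the corresponding quantity for the chain on $\mathbb Z$ with all masses $m_-$ and no friction, which is $(m_-^2W^4+4m_-W^2)^{-1/2}\le C/W$. Now (ii) follows from \eqref{Poi}.

(iii) We have $G_{11}(0)=n/(n+1)\le1$, and the first claim follows by letting $W\to0$ in \eqref{Poi}. For the second, take $v_j=\max(0,1-(j-1)/r)$ with $r=\lceil1/W\rceil$ in \eqref{Var}. The denominator is at most $1+r^{-1}+m_+W^2r+\gam_1W$, so $G_{11}(iW)\ge1-CW$. Thus
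$$
CW\ge G_{11}(0)-G_{11}(iW)=\frac2\pi\int_0^\infty\frac{W^2U_1(w)}{w^2(W^2+w^2)}\,dw\ge\frac1{\pi W^2}\int_0^WU_1(w)\,dw.\qedhere
$$
\end{proof}

\subsection{Replacing the chain by its left half}
Let $n\ge4$ and $n'=\lfloor n/2\rfloor$. Denote by $\tilde G$ and $\tilde U$ the functions $G$ and $U_1$ of the chain with masses $m_1,\dots,m_{n'}$.

\begin{lemma}\label{Cut}
For $w,\eta>0$,
$$
U_1(w+i\eta)\le3\tilde U(w+i\eta)+\frac8{m_-\eta\sum_{j=1}^{n'}a_j(w)^2}.
$$
\end{lemma}
\begin{proof}
Let $z=w+i\eta$, $v=G(z)e_1$ and $\tilde v=\tilde G(z)e_1$. These vectors solve the same equations at the sites $1,\dots,n'-1$. Hence $v_j-\tilde v_j=(v_1-\tilde v_1)u_j(z)$ for $j\le n'$. By \eqref{En} we have $m_-\eta|z|^2|v|^2\le U_1$, and similarly for $\tilde v$. Therefore
$$
(U_1-\tilde U)^2\le|z|^2|v_1-\tilde v_1|^2\le2(U_1+\tilde U)\,\omega,\qquad \omega:=\Big(m_-\eta\sum_{j\le n'}|u_j(z)|^2\Big)^{-1}.
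$$
If $U_1>3\tilde U$, then $U_1-\tilde U\ge(U_1+\tilde U)/2$, and so $U_1\le8\omega$.

It remains to bound $\omega$. We have $u_1=1$, and for $j\ge1$ the polynomial $u_{j+1}(z)$ is the determinant of the $j\times j$ matrix $\mathsf L-z^2\mathsf m-i\gam_1ze_1e_1^T$. As above, it has no zeros with $\Im z>0$. Factoring it, we see that $|u_j(w+i\eta)|\ge|u_j(w)|\ge|a_j(w)|$.
\end{proof}

\subsection{Pr\"ufer variables}
Let $0<w\le w_0$, where $w_0$ is a small constant which will be decreased finitely many times. Define $k=k(w)$ and $\beta=\beta(w)$ by
$$
2\cos k=2-\bar mw^2,\qquad \beta=w^2/\sin k .
$$
Both are smooth on $[0,w_0]$, with $k=\sqrt{\bar m}\,w+O(w^3)$ and $\beta=w/\sqrt{\bar m}+O(w^3)$. For a nonzero real solution $v$ of \eqref{Rec} with $z=w$, set
$$
\xi_j=e^{ik}v_j-v_{j-1}=R_je^{i\te_j}.
$$
Then $\Im\xi_j=v_j\sin k$, and
\begin{equation}\label{Step}
\xi_{j+1}=S_j\xi_j:=e^{ik}(\xi_j-\beta y_j\Im\xi_j)=e^{ik}\xi_j\big(1-\beta y_jf(\te_j)\big),\qquad f(\te)=e^{-i\te}\sin\te.
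\end{equation}
Thus the phase evolves by a skew product over the shift on mass sequences. We choose the lift for which
\begin{equation}\label{Phase}
\te_{j+1}-\te_j=k+\beta y_j\sin^2\te_j+O(w^2).
\end{equation}
Unless another solution is specified, $\xi_j,R_j,\te_j$ refer to $v=a$, so that $\xi_1=e^{ik}$.

The maps $S_j(w)$ are real-linear on $\mathbb C$ and have determinant one. Their first two derivatives in $w$ are uniformly bounded. Set
$$
B_j=S_{j-1}\cdots S_1,\qquad M_\ell(w)=\max_{j\le\ell+1}\|B_j(w)\|,
$$
and note that $\|B_j^{-1}\|=\|B_j\|$.

\begin{lemma}\label{Two}
There is $\ve_0>0$ such that the following holds for $w,w'\le w_0$.

(i) If $w\in[W,2W]$ and $\ell_0=\lceil\ve_0/W\rceil$, then $a_j^2+a_{j+\ell_0}^2\ge cW^{-2}R_j^2$ for all $j\ge1$.

(ii) If $\ell\ge1$ and $\ell|w-w'|M_\ell(w)^2\le\ve_0$, then
$$
M_\ell(w')\le2M_\ell(w),\qquad |R_{\ell+1}(w')-R_{\ell+1}(w)|\le C\ell|w-w'|M_\ell(w)^3 .
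$$
\end{lemma}
\begin{proof}
(i) Let $\Delta=a_j-a_{j-1}$ and $A=\max_{0\le r\le\ell_0}|a_{j+r}|$. Summing \eqref{Rec} twice, for small $\ve_0$ and $w_0$ we get
$$
|a_{j+r}-a_j-r\Delta|\le m_+w^2\ell_0^2A\le A/4,\qquad0\le r\le\ell_0.
$$
This gives first $A\le\frac43(|a_j|+\ell_0|\Delta|)$, and then, with $r=\ell_0$, that $\ell_0|\Delta|\le2(|a_j|+|a_{j+\ell_0}|)$. Since $R_j\le|\Delta|+k|a_j|$, the claim follows.

(ii) The maps $V_j=B_j(w)^{-1}B_j(w')$ satisfy
$$
V_{j+1}=\Big(I+B_{j+1}(w)^{-1}\big(S_j(w')-S_j(w)\big)B_j(w)\Big)V_j.
$$
Hence $\|V_j-I\|\le C\ell|w-w'|M_\ell(w)^2$ for $j\le\ell+1$, which implies both claims.
\end{proof}

\section{Limit theorems for the Pr\"ufer variables via martingale approximation}
In this section Assumption \ref{A1} is in force. Set $\Lambda=\Lambda(w)=\sigma^2w^2/(8\bar m)$. We will prove the following.

\begin{proposition}\label{Pr}
(i) If $w_0$ is small enough, then for all $w\le w_0$ and $\ell\ge1$,
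\begin{align}
\bbP\big(\log M_\ell>2\Lambda\ell+2+\tau\big)&\le8e^{-c\tau^2/(w^2\ell)},\qquad\tau>0,\label{Up}\\
\bbP\Big(\min_{\ell/2\le j\le\ell}\log R_{j+1}<\Lambda\ell/8-1\Big)&\le4e^{-cw^2\ell}.\label{Low}
\end{align}

(ii) Let $x,x'>0$ with $x'/x$ irrational. Consider the pair $(\log R_{n+1},\ \te_{n+1}-(n+1)k)$ at $w=x/\sqrt n$ and at $w'=x'/\sqrt n$. The resulting vector in $\bbR^4$ converges in distribution. In the limit, the two logarithms of the amplitudes are independent and are distributed as $Z_x$ and $Z_{x'}$.
\end{proposition}

By \eqref{Up}, every moment of $M_\ell$ is bounded as long as $w^2\ell$ is bounded.

\subsection{The decomposition and an averaging lemma}
If $Y$ is bounded and $\cF^r$-measurable, then $\|\bbE[Y|\cF_0]-\bbE[Y]\|_\infty\le C\phi_r\|Y\|_\infty$, see \cite{Br}. Hence
$$
\chi_j=\sum_{r\ge1}\bbE[y_{j+r}|\cF_j],\qquad d_j=y_j+\chi_j-\chi_{j-1}
$$
are bounded, and $(d_j)$ is a martingale difference sequence. Note that $\sigma^2=\bbE[y_0^2+2\chi_0y_0]$.

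Let $Y_0$ be a bounded $\cF_0$-measurable function and let $Y_j$ be its shifts. We call $(Y_j)$ \emph{regular} if
$$
\lim_{r\to\infty}\big\|r^{-1}\bbE[Y_1+\dots+Y_r|\cF_0]-\bbE[Y_0]\big\|_\infty=0.
$$
The sequences $y_j$, $y_j^2$ and $\chi_j$ are regular by the mixing inequality. For $\chi_jy_j$, write
$$
\bbE[\chi_jy_j|\cF_0]=\sum_{r\ge1}\bbE[y_jy_{j+r}|\cF_0].
$$
The $r$-th term is bounded by $C\phi_r$ and converges in $L^\infty$ to $\bbE[y_0y_r]$ as $j\to\infty$, so this sequence is regular too. Finally,
$$
d_j^2=y_j^2+2\chi_jy_j+(\chi_j^2-\chi_{j-1}^2)-2\chi_{j-1}d_j,
$$
which shows that $d_j^2$ is regular with mean $\sigma^2$.

\begin{lemma}\label{Av}
Fix an irrational $\lambda>0$. Let $\te_j$ and $\te_j'$ be the phases at the frequencies $w$ and $w'=\lambda w$, with any deterministic initial values. Let $(Y_j)$ be regular and let $F$ be a trigonometric polynomial in two variables with mean $\bar F$. Set $F_j=F(\te_j,\te_j')$ and $N=\lceil w^{-3/2}\rceil$. Then
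$$
\sum_{j=1}^\ell\big(Y_jF_j-\bbE[Y_0]\bar F\big)=\cN_{\lfloor\ell/N\rfloor}+o(1)\,\ell+O(N),
$$
where $\cN$ is a martingale which starts at $0$ and has increments $O(N)$. The error terms are bounded deterministically, and $o(1)\to0$ as $w\to0$, uniformly in $\ell$ and in the initial values.
\end{lemma}
\begin{proof}
It is enough to show that the sum over any block $l<j\le l+N$ has conditional expectation $o(N)$ given $\cF_l$, in $L^\infty$. We may then take the block sums minus their conditional expectations as the increments of $\cN$.

Split the block into pieces of length $r=\lceil w^{-1/2}\rceil$ and a remainder. On a piece $l'<j\le l'+r$, we have $F_j=F_{l'+1}+O(rw)$ by \eqref{Phase}, and $F_{l'+1}$ is $\cF_{l'}$-measurable. Regularity then gives
\begin{equation}\label{Freeze}
\Big\|\bbE\Big[\sum_{l<j\le l+N}(Y_j-\bbE[Y_0])F_j\,\Big|\,\cF_l\Big]\Big\|_\infty=o(N).
\end{equation}
It remains to treat $Y_j=1$ and $F=e^{i(p\te+q\te')}$ with $(p,q)\ne(0,0)$. Write $k'=k(w')$ and $\beta'=\beta(w')$. By \eqref{Phase},
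$$
F_{j+1}-F_j=iF_j\big(pk+qk'+y_j(p\beta\sin^2\te_j+q\beta'\sin^2\te_j')\big)+O(w^2).
$$
Since $\lambda$ is irrational, $|pk+qk'|$ is of order $w$. Sum over the block and divide by $pk+qk'$. This expresses $\sum F_j$ as $O(w^{-1}+Nw)$ plus a combination, with bounded coefficients, of $\sum y_jF_j\sin^2\te_j$ and $\sum y_jF_j\sin^2\te_j'$. Now apply \eqref{Freeze} with $Y_j=y_j$.
\end{proof}

\subsection{Proof of Proposition \ref{Pr}}
Take any real solution with deterministic initial value and $R_1=1$. By \eqref{Step},
$$
\log\xi_{\ell+1}-\log\xi_1-i\ell k=-\sum_{j=1}^\ell\Big(\beta y_jf(\te_j)+\tfrac12\beta^2y_j^2f(\te_j)^2\Big)+O(\ell w^3).
$$
In the linear term, insert $y_j=d_j+\chi_{j-1}-\chi_j$ and sum by parts. We have $f'(\te)=e^{-2i\te}$ and $f'(\te)\sin^2\te=f(\te)^2$. Using \eqref{Phase}, the right hand side becomes
$$
-\beta\sum_{j=1}^\ell d_jf(\te_j)-\sum_{j=1}^\ell\Big(\tfrac12\beta^2(y_j^2+2\chi_jy_j)f(\te_j)^2+\beta k\chi_jf'(\te_j)\Big)+O(w+\ell w^3).
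$$
The mean of $f^2$ over the circle is $-1/4$, and that of $f'$ is $0$. Lemma \ref{Av} therefore yields
\begin{equation}\label{Dec}
\log\xi_{\ell+1}-\log\xi_1-i\ell k=\Lambda\ell-\beta\sum_{j=1}^\ell d_jf(\te_j)+w^2\cN_{\lfloor\ell/N\rfloor}+o(1)w^2\ell+O(w^{1/2}),
\end{equation}
where $\cN$ is a martingale with increments $O(N)$. The sum involving $d_j$ is also a martingale, because $\te_j$ is $\cF_{j-1}$-measurable.

(i) Choose $w_0$ so that the last two terms of \eqref{Dec} are together at most $\Lambda\ell/2+1$ in absolute value. Up to time $\ell$, the squares of the bounds on the increments of the two martingale terms add up to $O(w^2\ell)$ and $O(w^4N\ell)=O(w^2\ell)$, respectively. By the maximal Azuma--Hoeffding inequality, with probability at least $1-4e^{-c\tau^2/(w^2\ell)}$,
$$
\tfrac12\Lambda j-1-\tau\le\log R_{j+1}\le2\Lambda j+1+\tau\qquad\text{for all }0\le j\le\ell.
$$
Taking $\xi_1=1$ and $\xi_1=i$ gives \eqref{Up}. Taking $\xi_1=e^{ik}$ and $\tau=\Lambda\ell/8$ gives \eqref{Low}.

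(ii) Take $\ell=n$ in \eqref{Dec}. Then $\Lambda n=t_x$, and the last three terms tend to $0$ in $L^2$. The remaining martingales, at the two frequencies, have increments $O(n^{-1/2})$. By Lemma \ref{Av} with $Y_j=d_j^2$, for every trigonometric polynomial $F$,
$$
n^{-1}\sum_{j\le n}d_j^2F(\te_j,\te_j')\to\sigma^2\bar F\quad\text{in }L^2.
$$
Hence the sums of products of increments converge in probability to constants. By the martingale central limit theorem \cite{McL} and the Cram\'er--Wold device, the martingales converge jointly to a centered Gaussian vector. Finally, $\Re f=\sin\te\cos\te$ has mean square $1/8$, and $\Re f(\te)\Re f(\te')$ has mean $0$. The limiting real parts are therefore independent, with variances $t_x$ and $t_{x'}$. \qed

\section{Frequencies of order $n^{-1/2}$: proof of Proposition \ref{Win}}\label{SecWin}
Fix a compact interval $I\subset(0,\infty)$ containing the support of $\psi$. In this section the constants may depend on $I$ and $\psi$. We write $w=x/\sqrt n$ with $x\in I$, and we abbreviate $\xi=\xi_{n+1}=Re^{i\te}$ and $M=M_n(w)$. Then $M^{-1}\le R\le M$, and all moments of $M$ are bounded uniformly in $n$ and $x$.

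\subsection{The transmission coefficient as a Poisson kernel}
Set
$$
\xi^\pm=e^{\pm ik}u_{n+1}-u_n,\qquad c_\pm=1-i\gam_2we^{\pm ik},\qquad\Xi=\frac{c_-\xi^+}{c_+\xi^-}.
$$
Using $\Im(u_{n+1}\bar u_n)=-\gam_1w$, a direct computation gives
$$
|\xi^-|^2-|\xi^+|^2=4\gam_1w\sin k,\qquad|c_+|^2-|c_-|^2=4\gam_2w\sin k,\qquad2iD\sin k=c_-\xi^+-c_+\xi^-.
$$
Consequently,
\begin{equation}\label{Xi}
1-|\Xi|^2=\frac{4w\sin k\,\big(\gam_1|c_-|^2+\gam_2|\xi^-|^2\big)}{|c_+\xi^-|^2}>0.
\end{equation}
With $\cP(\zeta)=(1-|\zeta|^2)/|1-\zeta|^2$, we obtain from \eqref{J} and \eqref{Col} that
\begin{equation}\label{TP}
\cT_n=g\,\cP(\Xi),\qquad g=\frac{4\gam_1\gam_2\,w\sin k}{\gam_1|c_-|^2+\gam_2|\xi^-|^2}\le\frac Cn.
\end{equation}
Let $\xi^b=B_{n+1}(-1)$ be the Pr\"ufer variable of the solution $b$. Then
\begin{equation}\label{Pert}
\xi^+=\xi\Big(1+i\gam_1w\,\frac{\xi^b}{\xi}\Big),\qquad\xi^-=\bar\xi\Big(1+i\gam_1w\,\overline{\Big(\frac{\xi^b}{\xi}\Big)}\Big),\qquad\Big|\frac{\xi^b}{\xi}\Big|\le M^2 .
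\end{equation}

\subsection{Averaging a smoothed kernel}
\begin{lemma}\label{Smooth}
For every fixed $\rho\in(0,1)$, as $n\to\infty$,
$$
\int\psi(x)\,ng\,\cP(\rho\Xi)\,dx\to\int\psi h\,dx\qquad\text{and}\qquad\int_I\cP(\rho\Xi)\,dx\to|I|\qquad\text{in }L^1.
$$
\end{lemma}
\begin{proof}
Let $H$ be a bounded continuous real function on $I\times\bbR$ and let $p$ be an integer. We claim that
\begin{equation}\label{Mode}
\int_IH(x,\log R)\,e^{2ip\te}dx\to\mathbf 1_{\{p=0\}}\int_I\bbE[H(x,Z_x)]\,dx\quad\text{in }L^2.
\end{equation}
For $p=0$, the first two moments converge to those of the constant limit, by Proposition \ref{Pr}(ii) and dominated convergence. For $p\ne0$, note that $(n+1)k=\sqrt{\bar mn}\,x+o(1)$ uniformly on $I$. The second absolute moment of the integral thus equals
$$
\iint_{I\times I}e^{2ip\sqrt{\bar mn}\,(x-x')}H_n(x,x')\,dx\,dx'+o(1),
$$
where the functions $H_n$ are uniformly bounded and converge almost everywhere by Proposition \ref{Pr}(ii). This tends to $0$ by the Riemann--Lebesgue lemma, which proves \eqref{Mode}.

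By \eqref{TP} and \eqref{Pert}, for each $x$ the bounded quantities
$$
\Xi-e^{2i\te}\qquad\text{and}\qquad ng-\frac{4\gam_1\gam_2\sqrt{\bar m}\,x^2}{\gam_1+\gam_2R^2}
$$
tend to $0$ in probability. The lemma follows by applying \eqref{Mode} to each term of the uniformly convergent series $\cP(\rho\Xi)=1+2\Re\sum_{p\ge1}\rho^p\Xi^p$.
\end{proof}

\subsection{Removing the smoothing}
Let $\mathcal G_n$ be the event that $M\le n^{1/30}$ for all $x\in I$. Apply \eqref{Up} on a grid of frequencies with spacing $n^{-2}$, and then Lemma \ref{Two}(ii). This shows that $\bbP(\mathcal G_n)\to1$. In the rest of this section primes denote derivatives in $w$, and $\vartheta$ is a continuous argument of $\Xi$.

\begin{lemma}\label{Der}
For large $n$, on $\mathcal G_n$ and for all $x\in I$,
$$
\vartheta'\ge cnM^{-4},\qquad|\vartheta''|\le Cn^2M^C,\qquad|g'|\le CM^C,\qquad\big|(\log|\Xi|)'\big|\le CnM^C|1-\Xi|.
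$$
\end{lemma}
\begin{proof}
Differentiating the product $B_{n+1}=S_n\cdots S_1$ gives $\|B_{n+1}'\|\le CnM^3$ and $\|B_{n+1}''\|\le Cn^2M^5$. On $\mathcal G_n$ we have $|\xi^\pm|\ge1/(2M)$ and $|\Xi|\ge1/2$ by \eqref{Pert}. The bounds on $\vartheta''$ and $g'$ follow. By \eqref{Xi}, the logarithmic derivative of $1-|\Xi|^2$ is $O(nM^C)$. Together with $1-|\Xi|^2\le2|1-\Xi|$, this gives the last bound.

For the first bound, differentiating \eqref{Rec} gives
$$
a_{n+1}a_n'-a_na_{n+1}'=2w\sum_{j=1}^nm_ja_j^2 .
$$
Since $R^2\te'=\Im(\bar\xi\xi')$ and $|a_{n+1}|\le R/\sin k$, we get
$$
\te'=\frac{2w\sin k}{R^2}\sum_{j=1}^nm_ja_j^2+O(w^{-1}).
$$
By Lemma \ref{Two}(i), the sum is at least $cnw^{-2}M^{-2}$. Hence $\te'\ge cnM^{-4}-C\sqrt n$. By \eqref{Pert} we have $\vartheta'=2\te'+O(\sqrt n\,M^6)$. Both error terms are negligible, because $M^{10}\le n^{1/3}$.
\end{proof}

Fix $\rho\in(0,1)$ and set
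$$
\Phi=2\arg(1-\rho\Xi)-2\arg(1-\Xi),\qquad Q=\frac{2\Xi}{1-\Xi}-\frac{2\rho\Xi}{1-\rho\Xi},\qquad E=\frac{1-\rho}{|1-\rho\Xi|},
$$
where the arguments are taken in $(-\pi/2,\pi/2)$. Then $\Re Q=\cP(\Xi)-\cP(\rho\Xi)$ and $|Q|\le2E/|1-\Xi|$. The quotient $(1-\Xi)/(1-\rho\Xi)$ is within distance $E$ of $1$, so $|\Phi|\le CE$. Moreover,
$$
\Phi'=\Im\big(Q\,\Xi'/\Xi\big)=\vartheta'\Re Q+(\log|\Xi|)'\Im Q.
$$
Solve this identity for $\Re Q$, and integrate the term containing $\Phi'$ by parts. By Lemma \ref{Der}, on $\mathcal G_n$ we obtain
\begin{align*}
n^{3/2}\Big|\int\psi(\sqrt n\,w)\,g\,\Re Q\,dw\Big|
&\le n^{3/2}\int\Big(\Big|\Big(\frac{\psi(\sqrt n\,w)g}{\vartheta'}\Big)'\Phi\Big|+\frac{|\psi(\sqrt n\,w)|\,g\,|(\log|\Xi|)'Q|}{\vartheta'}\Big)dw\\
&\le C\int_IM^CE\,dx,
\end{align*}
where $C$ does not depend on $\rho$. Now $E^2\le(1-\rho)\cP(\rho\Xi)$. By the Cauchy--Schwarz inequality, the moment bounds on $M$ and Lemma \ref{Smooth},
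$$
\limsup_{n\to\infty}\bbE\int_IM^CE\,dx\le C\sqrt{1-\rho}.
$$

The complement of $\mathcal G_n$ contributes $o(1)$. Indeed, $n^{3/2}\int|\psi(\sqrt n\,w)|\cT_n\,dw$ is bounded deterministically by Lemma \ref{Sum}(i) and (iii), while $ng\,\cP(\rho\Xi)\le C/(1-\rho)$. Combining these estimates with \eqref{TP} and Lemma \ref{Smooth}, we conclude that
$$
\limsup_{n\to\infty}\bbE\Big|n^{3/2}\int\psi(\sqrt n\,w)\cT_n(w)\,dw-\int\psi h\,dx\Big|\le C\sqrt{1-\rho}.
$$
Letting $\rho\to1$ completes the proof. \qed

\section{The remaining frequencies: proof of Proposition \ref{Tail}}\label{SecTail}
The main step is the following estimate, which keeps both the factor $w^2$ and the exponential decay.

\begin{lemma}\label{Mid}
Under Assumption \ref{A1} there is $t_0$ such that for all large $n$, and all $W\le w_0/2$ with $t:=W^2n\ge t_0$,
$$
\bbE\int_W^{2W}\cT_n(w)\,dw\le CW^3\big(e^{-ct}+\phi_{\lfloor n/4\rfloor}\big).
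$$
\end{lemma}

\begin{proof}[Proof of Proposition \ref{Tail} based on Lemma \ref{Mid}]
By Lemma \ref{Sum}(i) and (iii), the frequencies $w\le1/(K\sqrt n)$ contribute at most $CK^{-3}n^{-3/2}$ to the integral.

By \eqref{Tform}, for all $w>0$,
\begin{equation}\label{Crude}
\cT_n(w)\le\min\Big(2,\ \frac{C(1+w^2)}{a_n^2+a_{n+1}^2}\Big).
\end{equation}
For $w\le w_0$ we have $R_{n+1}\le|a_n|+|a_{n+1}|$, so \eqref{Low} gives $\bbE[\cT_n(w)]\le Ce^{-cw^2n}$. Thus the interval $[W_1,w_0]$, where $W_1=(C_1n^{-1}\log n)^{1/2}$, contributes $O(n^{-2})$ if $C_1$ is large.

Cover $[K/\sqrt n,W_1]$ by dyadic intervals. By Lemma \ref{Mid}, its contribution multiplied by $n^{3/2}$ is at most
$$
C\sum_{r\ge0}(2^rK)^3e^{-c4^rK^2}+C(\log n)^{3/2}\phi_{\lfloor n/4\rfloor}.
$$
The first term tends to $0$ as $K\to\infty$. The second tends to $0$ as $n\to\infty$, since $\phi_n$ is nonincreasing and summable.

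Next, let $w_*=\sqrt{5/m_-}$. For fixed $N$, the function $\log|A_N(w)\cdots A_1(w)v|$ is locally Lipschitz in $w$, uniformly in the masses and in the unit vector $v$. Hence $[w_0,w_*]$ is covered by finitely many intervals, on each of which Assumption \ref{A2} holds with the same $N$ and $\ve$. On such an interval, $\log|(a_{jN+1},a_{jN})|-\ve j$ is a submartingale in $j$ with bounded increments. The Azuma--Hoeffding inequality and \eqref{Crude} give $\bbE[\cT_n(w)]\le Ce^{-cn}$ on $[w_0,w_*]$.

Finally, for $w\ge w_*$, induction in \eqref{Rec} gives $|a_{n+1}|\ge(m_-w^2-3)^n$. By \eqref{Crude}, these frequencies contribute $O(4^{-n})$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{Mid}]
\emph{Step 1: growth in the left half.} We claim that for some $\kappa>0$ and all $w\in[W,2W]$,
\begin{equation}\label{Neg}
\bbE\Big[\Big(\sum_{j\le n'}a_j(w)^2\Big)^{-1}\Big]\le CW^4e^{-2\kappa t}.
\end{equation}
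By Lemma \ref{Two}(i), the sum is at least $cW^{-4}S$, where $S=W^2\sum_{j\le n/3+1}R_j^2$. By \eqref{Low} with $\ell=\lfloor n/3\rfloor$, we have $S\ge ce^{ct}$ outside an event of probability at most $4e^{-ct}$. In all cases $S\ge M_{\lceil W^{-2}\rceil}^{-2}$, so $\bbE[S^{-2}]\le C$ by \eqref{Up}. The Cauchy--Schwarz inequality now gives \eqref{Neg}.

\emph{Step 2: good and bad intervals.} Set $\eta=W^2e^{-\kappa t}$. Partition $[W,2W]$ into intervals $\Delta$ of a common length in $[\eta/2,\eta]$, with left endpoints $w_\Delta$. We put a hat on the quantities associated with the reflected chain $\hat m_j=m_{n+1-j}$. This chain has the same $\cT_n$, with the frictions interchanged, and Proposition \ref{Pr} applies to it because $\sum\phi_{r,R}<\infty$.

Let $\ell=\lfloor\delta n\rfloor$, where $\delta\le1/4$ will be chosen shortly. Call $\Delta$ \emph{good} if
$$
\log\hat R_{\ell+1}(w_\Delta)\ge c_2\delta t-1\qquad\text{and}\qquad\log\hat M_\ell(w_\Delta)\le C_2\delta t+2,
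$$
and \emph{bad} otherwise. By \eqref{Up} and \eqref{Low}, the constants $c_2,C_2>0$ can be chosen independently of $\delta$ so that
\begin{equation}\label{Bad}
\bbP(\Delta\text{ is bad})\le Ce^{-c\delta t}.
\end{equation}
We fix $\delta=\min(1/4,\kappa/(4C_2))$.

\emph{Step 3: the good intervals.} If $\Delta$ is good, then $\ell\eta\hat M_\ell(w_\Delta)^3\le Cte^{-\kappa t/4}$. If $t_0$ is large, Lemma \ref{Two}(ii) shows that $\hat R_{\ell+1}(w)\ge ce^{c_2\delta t}$ for every $w\in\Delta$. By Lemma \ref{Two}(i), on $\Delta$ we have
$$
\hat a_{\ell+1}^2+\hat a_{\ell+1+\ell_0}^2\ge cW^{-2}e^{2c_2\delta t}.
$$
Lemma \ref{Sum}(i) and (ii), applied to the reflected chain, now give
\begin{equation}\label{Good}
\sum_{\Delta\text{ good}}\int_\Delta\cT_n\,dw\le CW^2e^{-2c_2\delta t}\int_0^{2W}\big(\hat U_{\ell+1}+\hat U_{\ell+1+\ell_0}\big)dw\le CW^3e^{-2c_2\delta t}.
\end{equation}

\emph{Step 4: the bad intervals.} By Lemma \ref{Sum}(i), the Poisson formula and Lemma \ref{Cut},
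$$
\int_\Delta\cT_n\,dw\le C\eta\,U_1(w_\Delta+i\eta)\le C\eta\,\tilde U(w_\Delta+i\eta)+C\Big(\sum_{j\le n'}a_j(w_\Delta)^2\Big)^{-1}.
$$
There are at most $2W/\eta$ intervals. By \eqref{Neg}, the total expectation of the last term is at most
\begin{equation}\label{Err}
CW\eta^{-1}W^4e^{-2\kappa t}=CW^3e^{-\kappa t}.
\end{equation}
The nonnegative variable $\tilde U(w_\Delta+i\eta)$ is $\cF_{n'}$-measurable, whereas the event that $\Delta$ is bad belongs to $\cF^{n+1-\ell}$. By \eqref{Bad} and the definition of $\phi$-mixing,
\begin{equation}\label{Decouple}
\bbE\sum_{\Delta\text{ bad}}\eta\,\tilde U(w_\Delta+i\eta)\le\big(Ce^{-c\delta t}+\phi_{\lfloor n/4\rfloor}\big)\,\bbE\sum_\Delta\eta\,\tilde U(w_\Delta+i\eta).
\end{equation}
The function $\sum_\Delta\eta^2/((w-w_\Delta)^2+\eta^2)$ is bounded by $C$ on $\bbR$, and by $C\eta W/w^2$ when $|w|\ge4W$. By the Poisson formula and Lemma \ref{Sum}(iii) for the half chain,
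$$
\sum_\Delta\eta\,\tilde U(w_\Delta+i\eta)\le C\int_0^{4W}\tilde U\,dw+C\eta W\int_0^\infty w^{-2}\tilde U\,dw\le CW^3.
$$
Together with \eqref{Good}, \eqref{Err} and \eqref{Decouple}, this proves the lemma.
\end{proof}

\section{Independent and Markov masses, and a short discussion}\label{SecEx}
\subsection{Proof of Theorem \ref{Ex}}
We use Furstenberg's theorem in the following form, see \cite[Part A, Chapters II and III]{BL}. Let $g_1,g_2,\dots$ be iid in $SL(2,\bbR)$ with $\bbE\log\|g_1\|<\infty$. Suppose that the closed group generated by their support is not compact and preserves no finite union of lines. Then $r^{-1}\bbE\log|g_r\cdots g_1v|$ converges to a positive limit, uniformly over unit vectors $v$.

Fix $w>0$, and let $A$ and $A'$ be the matrices $A_j(w)$ corresponding to two distinct masses. Then $AA'^{-1}$ is a nontrivial upper triangular unipotent matrix, and $A'^{-1}A$ is a nontrivial lower triangular one. Hence any group containing $A$ and $A'$ satisfies the hypotheses above. This gives Assumption \ref{A2} in case (i), where Assumption \ref{A1} is clear.

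In case (ii) the chain is aperiodic, so $\phi_r$ and $\phi_{r,R}$ decay exponentially. Let $0<\tau_0<\tau_1<\cdots$ be the successive visits to the state $m$. The excursions $(m_j)_{\tau_{r-1}<j\le\tau_r}$ are iid, and both $(m)$ and $(m',m)$ occur with positive probability. We have
$$
\sigma^2=\frac{\bbE\big[(\sum_{\tau_0<j\le\tau_1}y_j)^2\big]}{\bbE[\tau_1-\tau_0]}.
$$
This is positive, since otherwise $m=m'=\bar m$.

The products of the matrices $A_j$ over the excursions are iid, and the group generated by their support contains the matrices of $m$ and of $m'$. Take $r=\lfloor N/\bbE[\tau_1-\tau_0]\rfloor$. Then $\bbE[|N-\tau_r|\,|\,\cF_0]=o(N)$, uniformly in the initial state. Since the matrices and their inverses are bounded, Furstenberg's theorem gives
$$
\bbE\big[\log|A_N\cdots A_1v|\,\big|\,\cF_0\big]\ge cr-o(N)
$$
uniformly in $v$, where $c>0$ may depend on $w$. This is positive for large $N$. \qed

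\subsection{The role of Assumption \ref{A2}, and what remains open}
Assumption \ref{A2} was used only for frequencies in $[w_0,w_*]$. Under Assumption \ref{A1} alone, Theorem \ref{Main} therefore holds for the part of the integral \eqref{J} over $(0,w_0]$. In particular, $\liminf n^{3/2}\bbE[J_n]\ge(T_1-T_2)\cC(\gam_1,\gam_2)$ when $T_1>T_2$.

Correlations can make the Lyapunov exponent vanish at a positive frequency, as in the random dimer model \cite{DWP}. Assumption \ref{A2} then fails, and we expect a larger current. We also leave open the rate of convergence in Theorem \ref{Main}, and whether the convergence holds almost surely.

\end{document}
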